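\documentclass[12pt,oneside]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{exmp}[thm]{Example}
\newcommand{\cc}{{\mathbf C}}
\newcommand{\rr}{{\mathbf R}}
\newcommand{\zz}{{\mathbf Z}}
\newcommand{\ov}{\overline}
\newcommand{\pd}{\partial}
\newcommand{\e}{\epsilon}
\newcommand{\var}{\varphi}
\newcommand{\cL}{\mathcal}
\newcommand{\RE}{\operatorname{Re}}
\newcommand{\IM}{\operatorname{Im}}
\newcommand{\dist}{\operatorname{dist}}

\title[The local hull at an elliptic complex tangent]{The local hull of a real submanifold at an elliptic complex tangent of arbitrary dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the dimension of the local hull of every real analytic $n$-dimensional submanifold of $\cc^n$ that is a higher order perturbation of a product of $p$ elliptic Bishop quadrics and a real space. For $n=2p$ these are CR singularities of maximum complex tangent space, abelian or not. The dimension is $n+p+d$, where $d$ is the rank of a Lie algebra of formal vector fields computed from the Taylor series of the submanifold. The hull lies in the real leaves of a singular holomorphic foliation, whose convergence requires no condition on small divisors. It follows that formal flattening implies holomorphic flattening, and that for $p\geq2$ the hull has interior points, except for a set of submanifolds of infinite codimension.
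\end{abstract}

\maketitle

\section{Introduction and main results}

\subsection{Introduction}
Let $M$ be a real submanifold of dimension $n$ in $\cc^n$. Near a point where its tangent space contains no complex line, small compact pieces of $M$ are polynomially convex. A local hull can therefore arise only at a CR singularity. Bishop \cite{Bi65} found that $M$ bounds a family of analytic discs near an elliptic point with a one-dimensional complex tangent space. This case was settled by Kenig--Webster \cite{KW82,KW84}, Moser--Webster \cite{MW83}, Moser \cite{Mo85}, Huang--Krantz \cite{HK95} and Huang \cite{Hu98}. The local hull is a Levi-flat manifold of dimension $n+1$, and a real analytic $M$ can be mapped biholomorphically into $\cc\times\rr^{n-1}$.

Gong and Stolovitch took up the opposite extreme, where the complex tangent space has dimension $p=n/2$. For \emph{abelian} singularities of elliptic type they obtained a convergent normal form and read off from it a hull of dimension $3p$; see \cite{GS16} and the survey \cite{GS26}. In \cite{GS19} they showed that this route is not available in general. There is an elliptic singularity in $\cc^6$ for which all Poincar\'e--Dulac normal forms of the associated reversible map diverge.

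In this paper we find the dimension of the hull without the abelian assumption, and for complex tangent spaces of all dimensions. Let $n=p+k$ with $k\geq p\geq1$, and use coordinates $(z,w)\in\cc^p\times\cc^k$. Put
\begin{gather*}
q_j=|z_j|^2+\gamma_j(z_j^2+\ov z_j^2),\qquad 0\leq\gamma_j<1/2,\\
q(z,\ov z,x)=(q_1,\dots,q_p,x),\qquad x\in\rr^{k-p}.
\end{gather*}
We give $z,\ov z$ weight $1$ and $x,w$ weight $2$, and write $O(l)$ for terms of weight at least $l$. We consider the submanifolds
\begin{equation}\label{M}
M\colon\ w=F(z,\ov z,x),\qquad F=q+O(3),
\end{equation}
where $F$ is $\cc^k$-valued and smooth or real analytic. For $p=1$ these are Bishop's elliptic points. For $k=p$ they are all higher order perturbations of an elliptic product quadric. We assume nothing about deck transformations, resonances or small divisors. The $\gamma_j$ may vanish or coincide.

For a compact set $K$, let $\widehat K$ be its polynomial hull. Let $H(K)$ be its hull of holomorphy, the intersection of all pseudoconvex open sets containing $K$. Then $K\subset H(K)\subset\widehat K$.

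\subsection{A formal invariant}
For $a\in\zz^p$ put
$$
e_a=\prod_{a_j>0}z_j^{a_j}\prod_{a_j<0}\ov z_j^{\,-a_j},\qquad |a|=\sum|a_j|.
$$
Call $a$ \emph{mixed} if it has both positive and negative entries. In section~\ref{secformal} we construct a formal holomorphic map $W(z,w)=w+O(3)$ and formal vector fields $V_a$ on $\cc^k$ such that
\begin{equation}\label{nf}
W=e^{V}(\ov W)\quad\text{on } M,\qquad V=\sum_{a\ \mathrm{mixed}}e_aV_a .
\end{equation}
Here $e^V$ is the time-one flow of $V$ in the variables $w$, with $z,\ov z$ frozen. Thus $V$ is the obstruction to making $W$ real on $M$. Let $\mathfrak g$ be the Lie algebra generated by the $V_a$, and define
$$
d=d(M)=\operatorname{rank}\mathfrak g,\qquad 0\leq d\leq k.
$$
The rank is taken over the field of fractions of $\cc[[w]]$. When $p=1$ there is no mixed $a$, so $d=0$.

\subsection{The dimension of the hull}
Our main result is the following.

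\begin{thm}\label{main}
Let $M$ be given by \eqref{M} and let $K$ be a compact neighborhood of the origin in $M$.
\begin{enumerate}
\item[(i)] If $M$ is $C^\infty$, then $H(K)$ contains smooth submanifolds of dimension $n+p+d$ in every neighborhood of the origin.
\item[(ii)] If $M$ is real analytic and $K$ is sufficiently small, then $\widehat K$ lies in a subanalytic set of dimension $n+p+d$.
\end{enumerate}
In case (ii), both $H(K)$ and $\widehat K$ therefore have Hausdorff dimension exactly $n+p+d$. They have interior points if and only if $d=k$.
\end{thm}

\subsection{A convergent foliation}
We make no claim that $W$ and $V$ converge. The foliation that they define does converge, and it confines the hull.

\begin{thm}\label{fol}
Let $M$ be real analytic. After a holomorphic change of coordinates $(z,w)\to(z,w+O(3))$, there are holomorphic vector fields $Y_1,\dots,Y_N$ on $(\cc^k,0)$ generating an involutive module of rank $d$, and an anti-holomorphic map $c(w)=\ov w+O(|w|^2)$ preserving this module, with the following property. If $\e>0$ and $K\subset M$ is a sufficiently small compact neighborhood of $0$, then every $(z,w)\in\widehat K$ satisfies
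\begin{equation}\label{leaf}
c(w)=\exp\Bigl(\sum s_iY_i\Bigr)(w)\quad\text{for some } s\in\cc^N,\ |s|<\e .
\end{equation}
\end{thm}

The fields $\pd/\pd z_j$ and $Y_i$ define a singular holomorphic foliation of dimension $p+d$. The theorem says that the hull meets only those leaves which are real with respect to $c$. The foliation need not have a holomorphic first integral (Example~\ref{darboux}).

\subsection{Flattening and hulls with interior}
We say that $M$ can be holomorphically (resp.\ formally) \emph{flattened} if there are $k$ holomorphic functions (resp.\ formal holomorphic series) that are real on $M$ and have independent differentials at $0$.

\begin{cor}\label{flat}
For a real analytic $M$ given by \eqref{M}, the following are equivalent:
\begin{enumerate}
\item[(a)] $M$ can be formally flattened;
\item[(b)] $M$ can be holomorphically flattened;
\item[(c)] the local hull has the least possible dimension $n+p$.
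\end{enumerate}
\end{cor}

For $p=1$ this recovers the flattening theorems quoted above. For $p\geq2$ flatness is exceptional.

\begin{cor}\label{generic}
Let $p\geq2$. Each of the dimensions $n+p,\dots,2n$ occurs for the local hull of some polynomial perturbation of the quadric $w=q$. The local hull of $M$ has interior points unless the Taylor series of $F$ lies in a set of infinite codimension.
\end{cor}

Hulls with interior also occur among the manifolds with the maximum number of deck transformations studied in \cite{GS19}; see Example~\ref{deck}. We do not describe the boundary of the hull, and we do not treat quadrics with hyperbolic or complex factors.

\subsection{Method and related work}
Away from its CR singular set, $M$ carries $p$ foliations by circles that bound analytic discs. In section~\ref{secdiscs} we show that they generate a Lie algebra of rank $p+d$. This gives the lower bound in section~\ref{seclower}. It also shows that the formal foliation converges on an open subset of a weighted blow-up, from which we obtain convergence at the origin in section~\ref{secconv}. The upper bound is proved in section~\ref{secupper} by applying the local maximum principle in a family of metrics that collapse onto the leaves.

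Theorem~\ref{main} is a counterpart, for totally real manifolds with a CR singularity, of the minimality theorem of Tumanov \cite{Tu88} and its converse \cite{BR90}. Section~\ref{seclower} adapts Tumanov's propagation argument \cite{Tu94}. The deformation theory of attached discs is standard \cite{Gl94}, and hulls of perturbed tori were studied in \cite{Al81,Be81}. In real codimension two, flattening is related to the CR orbits in \cite{DTZ05,HY17}. Lemma~\ref{mero} is an elementary instance of the phenomenon in \cite{Ga73}. The charts of Lemma~\ref{chart} are a holomorphic version of those in \cite{NSW85,St11}.

\subsection{Notation}
The unit disc is $\Delta$. A bar over a formal series or vector field conjugates its coefficients. The field $\pd/\pd w_i$ has weight $-2$. A module of vector fields is \emph{saturated} if it contains every field that lies in its span over the field of fractions.

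\section{A formal normal form}\label{secformal}

\begin{lemma}\label{dec}
Each weighted homogeneous polynomial in $(z,\ov z,x)$ is uniquely a sum $\sum_ae_ac_a(q)$ of terms of the same weight, where the $c_a$ are polynomials.
\end{lemma}
\begin{proof}
It suffices to treat one variable $z_j$. The two roots of $q_j$ in $\ov z_j/z_j$ have different moduli; they are $0$ and $\infty$ if $\gamma_j=0$. So $q_j$ divides no nonzero polynomial $\alpha z_j^l+\beta\ov z_j^{\,l}$. By counting dimensions, $z_j^l$ and $\ov z_j^{\,l}$ span a complement to the multiples of $q_j$ in degree $l\geq1$. The lemma follows by induction on $l$.
\end{proof}

\begin{prop}\label{formal}
Equation \eqref{nf} has a formal solution such that $W=w+O(3)$, $V$ has weight at least $1$, and $\ov V_a=-V_{-a}$.
\end{prop}
\begin{proof}
Start with $W=w$, $V=0$ and $l=3$. Suppose that $R=W-e^V(\ov W)$ is $O(l)$ on $M$. Since $\ov V=-V$,
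$$
\ov R=\ov W-e^{-V}(W)=-R+O(l+1).
$$
Thus the part of $R$ of weight $l$ is $\sum e_ac_a(q)$ with $\ov c_a=-c_{-a}$. For mixed $a$, add $c_a(w)\cdot\pd_w$ to $V_a$. Subtract
$$
\tfrac12c_0(w)+\sum_{a\geq0,\ a\neq0}z^ac_a(w)
$$
from $W$. The new error is $O(l+1)$, and the relations $\ov V_a=-V_{-a}$ are preserved.
\end{proof}

From now on $(W,V)$ is any solution with these properties. Proposition~\ref{rank} will show that $d$ does not depend on the choice. Let $\cL T$ be the module of all formal vector fields on $\cc^k$ that lie in the span of $\mathfrak g$ over the field of fractions. It is saturated, involutive and of rank $d$, and $\ov{\cL T}=\cL T$.

\section{Analytic discs and their Lie algebra}\label{secdiscs}

\subsection{Rescaling}
Let $\delta_r(z,w)=(rz,r^2w)$. The manifold $M_r=\delta_r^{-1}M$ is given by
$$w=r^{-2}F(rz,r\ov z,r^2x),$$
and $M_0$ is the quadric $w=q$. We use $(z,x)$ as coordinates on every $M_r$.

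An \emph{$r$-series} is a formal power series in $r$ whose coefficients are real analytic on a fixed connected open set. Put
$$W_r=r^{-2}W\circ\delta_r,\qquad V_r=\sum e_aV_{a,r},\qquad V_{a,r}=r^{|a|}\delta_r^*V_a.$$
These are $r$-series with polynomial coefficients. We have $W_r=w+O(r)$, $V_r=O(r)$ and $V_{a,r}=O(r^{|a|-2})$. On $M_r$,
\begin{equation}\label{nfr}
W_r=e^{V_r}(\ov W_r).
\end{equation}
If $g$ is an $r$-series on an open subset of $\rr^k$, then $g(W_r)$ is defined on $M_r$ by Taylor expansion about $q$.

\begin{lemma}\label{frob}
Let $\mathfrak a$ be a Lie algebra of real vector fields on an open subset of $\rr^m$, whose coefficients are $r$-series divided by powers of $r$. Suppose that $\mathfrak a$ has rank $\nu$ over the field of fractions. Near each point of a dense open set there are $m-\nu$ real $r$-series that are annihilated by $\mathfrak a$ and have independent differentials at $r=0$. They can be taken convergent if the fields of $\mathfrak a$ converge.
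\end{lemma}
\begin{proof}
Take $\nu$ independent fields in $\mathfrak a$. Among their $\nu\times\nu$ minors choose one of lowest order in $r$, say the first. Where its leading coefficient does not vanish, Cramer's rule gives a basis
$$\pd_i+\sum_{l>\nu}b_{il}\pd_l,\qquad i\leq\nu,$$
of the span of $\mathfrak a$, in which the $b_{il}$ are $r$-series. The span is closed under brackets, so these fields commute. Apply the Frobenius theorem with the parameter $r$. In the formal case one straightens the fields at $r=0$ and solves order by order with the Poincar\'e lemma.
\end{proof}

\subsection{Families of attached discs}\label{lin}
Fix $j\leq p$. Let $\var(\tau;y)$ be a smooth family of analytic discs attached to a totally real $n$-manifold, depending on $n-1$ real parameters $y$. Call it \emph{regular} if
\begin{itemize}
\item $\var',\var_{y_1},\dots,\var_{y_{n-1}}$ form a basis of $\cc^n$ at each $\tau\in\ov\Delta$;
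\item the $z_j$ component of $\var$ has a simple zero at $\tau=0$.
\end{itemize}
On $\pd\Delta$, the vectors $Z_0=i\tau\var'$ and $Z_l=\var_{y_l}$ then form a real basis of the tangent space of the manifold. A holomorphic variation of $\var$ has the form
\begin{equation}\label{vari}
a_0Z_0+\dots+a_{n-1}Z_{n-1},\qquad \tau a_0,a_1,\dots,a_{n-1}\ \text{holomorphic}.
\end{equation}
Its normal component on $\pd\Delta$ is given by the functions $\IM a_l$. By the Schwarz formula these can be prescribed arbitrarily. They all vanish exactly when
$$a_0=c_0+b\tau+\ov b/\tau,\qquad a_l=c_l\quad(l\geq1),$$
with $b\in\cc$ and $c_l\in\rr$. These $n+2$ real constants are determined by the $z_j$ component of the variation at $\tau=0$ and by its value at one boundary point.

With these normalizations the linearized boundary problem is an isomorphism in each H\"older space $C^{m,\alpha}$, $0<\alpha<1$. By the implicit function theorem, a regular family persists under small smooth deformations of the boundary condition, which may depend on $\tau\in\pd\Delta$. By elliptic regularity the solutions are smooth in all variables. For real analytic data they are real analytic, as one sees by working in the Banach algebra of Fourier series with $\sum|c_m|e^{\e|m|}<\infty$.

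Let $U$ be a ball whose closure lies in $\{u\in\rr^k\colon u_1,\dots,u_p>0\}$, and let $\Omega=q^{-1}(U)$. For small $r$ this is a totally real open subset of $M_r$. It is fibered by the tori $T_u=\{q=u\}$. Let $f_j$ map $\Delta$ conformally onto the ellipse $\{q_j<1\}$, with $f_j(0)=0$. The quadric bounds the discs
$$
z_j=\sqrt{u_j}\,f_j(\tau),\qquad z_l=\text{const}\ \ (l\neq j),\qquad w=u,
$$
with parameters $y=((z_l)_{l\neq j},u_j,x)$. This family is regular, since $f_j'\neq0$ on $\ov\Delta$ and $\pd q_l/\pd\ov z_l\neq0$ for $z_l\neq0$. So it deforms to a regular family $\var_j(\tau;y,r)$ attached to $M_r$, whose boundaries foliate a neighborhood of $\ov\Omega$.

Let $L_j$ be the vector field $\pd/\pd\theta$ along the circles $\var_j(e^{i\theta};y,r)$. Its flow is $2\pi$-periodic. At $r=0$ the flows of $L_1,\dots,L_p$ form the standard action of the torus on each $T_u$.

Even if $M$ is only smooth, the Taylor series in $r$ of $\var_j$ and $L_j$ are $r$-series. Indeed, up to any given order they coincide with those of a polynomial truncation of $F$.

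\subsection{The rank of the Lie algebra}
We first identify the first integrals of the $L_j$.

\begin{lemma}\label{first}
Let $\psi$ be a real $r$-series on $\Omega$ with $L_1\psi=\dots=L_p\psi=0$. Then $\psi=g(W_r)$, where $g$ is a real $r$-series on $U$ and $V_{a,r}g=0$ for all $a$.
\end{lemma}
\begin{proof}
Suppose that $g$ is real and
$$
\psi-g(W_r)=r^l\chi+O(r^{l+1}),\qquad V_{a,r}g=r^lh_a+O(r^{l+1}).
$$
For $l=0$ this holds with $g=0$. Only finitely many $h_a$ are nonzero.

On the boundary of a disc $\var_j$ the series $\psi$ is constant, while the coefficients of $g(W_r)$ extend holomorphically to the disc. Hence $\chi$ extends holomorphically to each disc of the quadric, for every $j$. By Fourier expansion, $\chi|_{T_u}$ extends holomorphically to the product of the ellipses $\{q_j<u_j\}$.

Since $V_r=O(r)$, formula \eqref{nfr} gives
$$
g(W_r)=(e^{V_r}g)(\ov W_r)=\ov{g(W_r)}+r^l\sum e_ah_a(q)+O(r^{l+1}).
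$$
As $\psi$ is real, we obtain
$$\chi-\ov\chi+\sum h_a(u)e_a=0\quad\text{on } T_u.$$
The left-hand side is harmonic in each variable, so it vanishes on the whole product of ellipses. Expand it at $z=0$. Mixed monomials occur only in the last sum, so all $h_a$ vanish. Then $\chi=\ov\chi$ is constant on $T_u$, say $\chi=\chi_0(q)$. Replacing $g$ by $g+r^l\chi_0$ gives the induction hypothesis for $l+1$.
\end{proof}

\begin{prop}\label{rank}
The Lie algebra $\mathfrak L$ generated by the $r$-series $L_1,\dots,L_p$ has rank $p+d$. Near some point of $\Omega$ it has $k-d$ first integrals $\psi_i=g_i(W_r)$ with independent differentials at $r=0$, where the $g_i$ are annihilated by $\delta_r^*\mathfrak g$. If $M$ is real analytic, the $\psi_i$ can be taken convergent.
\end{prop}
\begin{proof}
Let $p+d'$ be the rank of $\mathfrak L$. It does not change when $U$ is shrunk.

The algebra $\mathfrak g$ is spanned by real fields. Lemma~\ref{frob} gives $k-d$ independent real first integrals $g$ of $\delta_r^*\mathfrak g$ on a smaller ball $U$. By \eqref{nfr} each $g(W_r)$ is real on $\Omega$. Its coefficients on a disc $\var_j$ are holomorphic and real on the boundary, hence constant. So $L_jg(W_r)=0$. This gives $p+d'\leq n-(k-d)$, that is, $d'\leq d$.

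Conversely, Lemma~\ref{frob} gives $k-d'$ independent real first integrals $\psi_i$ of $\mathfrak L$ near some point $y_0\in\Omega$. They converge if $M$ is real analytic. Let $\sigma$ be an analytic local section of $q$ through $y_0$, and put
$$
\Theta(\theta,u)=e^{\theta_1L_1}\circ\dots\circ e^{\theta_pL_p}(\sigma(u)).
$$
This map is $2\pi$-periodic in each $\theta_j$. At $r=0$ it is a diffeomorphism from $(\rr/2\pi\zz)^p\times U'$ onto $q^{-1}(U')$, for a small ball $U'$. For small $\theta$ the series $\psi_i\circ\Theta$ is independent of $\theta$. So $\psi_i$ extends to an $r$-series on $q^{-1}(U')$, and $L_j\psi_i=0$ there by analytic continuation.

By Lemma~\ref{first}, $\psi_i=g_i(W_r)$, where the $g_i$ are annihilated by $\delta_r^*\mathfrak g$. They are independent at $r=0$. Thus $d\leq k-(k-d')=d'$.
\end{proof}

\section{A lower bound for the hull}\label{seclower}

In this section we prove Theorem~\ref{main} (i). By Proposition~\ref{rank}, some minor of size $p+d$ formed from iterated brackets of the $L_j$ has a nonzero Taylor series in $r$ at some point $m_*\in\Omega$. So $p+d$ brackets are independent at $m_*$ for all small $r>0$. Fix such an $r$ and put $H=\delta_r^{-1}H(K)$.

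We use the continuity principle in the following form. If a continuous compact connected family of analytic discs has its boundaries in $H$, and one disc lies in $H$, then all of them do. This holds because it holds for each pseudoconvex open set containing $\delta_r^{-1}K$. As $r'$ decreases from $r$ to $0$, the discs $\delta_{r'}\var_j(\cdot\,;y,r')$ shrink to the origin with boundaries in $K$. Hence the discs $\var_j(\cdot\,;y,r)$ lie in $H$.

Let $m\in\Omega$. Call $v\in T_mM_r$ a \emph{direction} at $m$ if there are a neighborhood $O$ of $m$ in $M_r$ and a smooth map $\Gamma\colon O\times[0,\e)\to H$ such that
$$
\Gamma(\cdot,0)=\mathrm{id},\qquad \pd_s\Gamma(m,0)\equiv iv\mod T_mM_r .
$$
Let $D_m$ be the real span of the directions at $m$. Taking $\Gamma=\var_j(e^{i\theta-s};y,r)$ shows that $L_j(m)\in D_m$.

\subsection{Pushing discs into the hull}
Fix $j$ and write $\var=\var_j(\cdot\,;\cdot,r)$. Let $m_0=\var(e^{i\theta_0};y_0)\in\Omega$, and let $\Gamma_1,\dots,\Gamma_\nu$ define directions $v^1,\dots,v^\nu$ at $m_0$. Extend each $\Gamma_i$ smoothly to $s<0$. Choose smooth functions $\beta_i(\theta)\geq0$ of mean $1$ with disjoint supports close to $\theta_0$. Fix a point $\theta_1\neq\theta_0$ outside these supports.

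We look for discs $\psi(\tau;y,\e)$, with $\e\in\rr^\nu$, such that
$$
\psi(e^{i\theta})\in\Gamma_i\bigl(M_r,\e_i\beta_i(\theta)\bigr)\quad\text{for }\theta\in\operatorname{supp}\beta_i,
$$
and $\psi(e^{i\theta})\in M_r$ for all other $\theta$. We normalize them by $\psi(e^{i\theta_1})=\var(e^{i\theta_1};y)$ and by the vanishing of the $z_j$ component of $\psi(0)$. By subsection~\ref{lin} these discs exist for small $\e$ and $y$ near $y_0$, and $\psi=\var$ at $\e=0$. When all $\e_i\geq0$ their boundaries lie in $H$, and so do the discs.

Let $\sum_lv^i_l(\theta)Z_l$ be the direction defined by $\Gamma_i$ at $\var(e^{i\theta};y_0)$. At $(y_0,0)$ the derivative $\pd\psi/\pd\e_i$ has the form \eqref{vari}, with coefficients satisfying
\begin{equation}\label{ail}
\IM a^i_l=\beta_iv^i_l\ \text{ on }\pd\Delta,\qquad a^i_l(e^{i\theta_1})=0 .
\end{equation}

\begin{lemma}\label{prop}
If $m_0,m_1\in\Omega$ lie on one orbit of $L_j$, then the differential of the flow of $L_j$ maps $D_{m_0}$ into $D_{m_1}$.
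\end{lemma}
\begin{proof}
Take $\nu=1$, drop the index $i$, and let $m_1=\var(e^{i\theta_1};y_0)\neq m_0$. For small $\e\geq0$ the map $(\theta,y)\mapsto\psi(e^{i\theta};y,\e)$ parametrizes $M_r$ near $m_1$. So $\psi(e^{i\theta-s};y,\e)$ defines a direction at $m_1$, namely $\pd_\theta\psi(e^{i\theta_1};y_0,\e)$.

The subspace $D_{m_1}$ is closed. It therefore contains the derivative of this vector at $\e=0$, which by \eqref{ail} is $\sum_l\pd_\theta a_l(e^{i\theta_1})Z_l$. For $l\geq1$ the Poisson formula gives
$$
\pd_\theta a_l(e^{i\theta_1})=C\int\frac{\beta(\theta)v_l(\theta)}{|e^{i\theta}-e^{i\theta_1}|^2}\,d\theta,
$$
where $C$ is a nonzero real constant. Also $Z_0=L_j$ belongs to $D_{m_1}$. Letting $\beta$ concentrate at $\theta_0$, we obtain
$$\sum_lv_l(\theta_0)Z_l(e^{i\theta_1})\in D_{m_1}.$$
In the coordinates $(\theta,y)$ the flow of $L_j$ is a translation, so this vector is the image of $v$.
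\end{proof}

\subsection{Proof of Theorem~\ref{main} (i)}
Let $Y$ be a smooth vector field with values in $D$. By Lemma~\ref{prop}, $(e^{tL_j})^*Y$ has values in $D$, and hence so does $[L_j,Y]$. Thus $D$ contains all iterated brackets of the $L_j$, and $\dim D_{m_*}\geq p+d$.

Take $j=1$, $m_0=m_*$ and $\nu=p+d-1$. Choose directions $v^1,\dots,v^\nu$ that are independent modulo $L_1$. By \eqref{ail}, the vectors $(\IM a^i_l(0))_{l\geq1}$ are the means of $\beta_i(v^i_l)_{l\geq1}$. They are independent if the supports of the $\beta_i$ are close enough to $\theta_0$.

Consider the map $(\tau,y,\e)\mapsto\psi(\tau;y,\e)$ at $(0,y_0,0)$. The $\tau$-derivatives span $\cc\var'(0)$, and the $y$-derivatives give the real span of the $\var_{y_l}(0)$. Since $\var'(0)$ and the $\var_{y_l}(0)$ form a basis of $\cc^n$, the map has rank
$$2+(n-1)+\nu=n+p+d.$$
Restricting it to $\e_i>0$, we get a submanifold of this dimension in $H$. Its image under $\delta_r$ lies in $H(K)$ and within $O(r)$ of the origin. \qed

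\section{Convergence of the foliation}\label{secconv}

From now on $M$ is real analytic.

\subsection{Two lemmas}

\begin{lemma}\label{mero}
Let $a,b\in\cc[[z,w]]$ with $b\neq0$. Suppose that $(a/b)\circ\delta_r$, as a series in $r$, is a quotient of functions holomorphic in $(r,z,w)$ near some point $(0,z_0,w_0)$. Then $a/b$ is a quotient of convergent power series.
\end{lemma}
\begin{proof}
Moving $(z_0,w_0)$ slightly, we may assume the following at this point: $z_1\neq0$, the part of $b$ of lowest weight does not vanish, and $(a/b)\circ\delta_r$ is a holomorphic function divided by a power of $r$.

Choose weighted homogeneous polynomial coordinates $(\xi_1,\xi')$ in which $\delta_r(z_0,w_0)=(r,0)$. Then $b(\xi_1,0)\neq0$. By the Weierstrass preparation theorem we may assume that
$$b=\xi_1^m+\sum_{i=1}^mb_i(\xi')\xi_1^{m-i}.$$
Evaluate the given function at $r=\xi_1$ and at the point $\delta_{\xi_1}^{-1}(\xi)$. This yields a function $R$, holomorphic near a small circle $\{|\xi_1|=\e,\ \xi'=0\}$, whose Taylor series in $\xi'$ is $a/b\in\cc((\xi_1))[[\xi']]$.

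Write $R=\sum_{l\in\zz}R_l(\xi')\xi_1^l$. The $R_l$ are convergent. Since $bR=a$,
$$
R_{l-m}+\sum_{i=1}^mb_iR_{l-m+i}=0\qquad(l<0).
$$
This is a linear system for the $b_i$ with coefficients in $\cc\{\xi'\}$. As this ring is noetherian, finitely many of the equations imply the others. By faithful flatness of $\cc[[\xi']]$ over $\cc\{\xi'\}$, the system has a convergent solution. Let $\tilde b$ be the corresponding monic polynomial. Then $\tilde a=\tilde bR$ contains no negative power of $\xi_1$, so it is holomorphic at the origin, and $a/b=\tilde a/\tilde b$.
\end{proof}

\begin{lemma}\label{flow}
Let $Y_1,\dots,Y_N$ be holomorphic vector fields on a ball in $\cc^k$ with $[Y_i,Y_j]=\sum c_{ij}^lY_l$, where the $Y_i$ and the holomorphic functions $c_{ij}^l$ are bounded. Put $E(s,w)=\exp(\sum s_iY_i)(w)$. For small $s$ and for $w$ in the ball of half the radius,
$$
Y_i(E)=\pd_wE\cdot\sum_lA_{il}Y_l(w),\qquad\frac{\pd E}{\pd s_i}=\sum_lB_{il}Y_l(E),
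$$
where $A,B$ are holomorphic in $(s,w)$ and equal to $I+O(|s|)$. The constants depend only on $N$, the ball and the bounds.
\end{lemma}
\begin{proof}
Let $Y=\sum s_jY_j$. At the point $w$, the vectors $X_i(t)=(e^{tY})^*Y_i$ satisfy the linear system
$$\dot X_i=\sum_{j,l}s_jc_{ji}^l(e^{tY}w)X_l.$$
Hence $X_i(t)=\sum_lA_{il}(ts,w)Y_l(w)$, which gives the first identity. The second follows from the formula $\pd E/\pd s_i=\pd_wE\cdot\int_0^1X_i(t)\,dt$.
\end{proof}

\subsection{The foliation}

\begin{prop}\label{conv}
After a holomorphic change of coordinates $(z,w)\to(z,w+O(3))$, there is a saturated involutive module $\cL Y$ of holomorphic vector fields on $(\cc^k,0)$, of rank $d$, with the following properties. Write $W$ in the new coordinates and put $\vartheta=W(0,\cdot)$.
\begin{enumerate}
\item[(a)] $\vartheta$ maps the formal completion of $\cL Y$ onto $\cL T$.
\item[(b)] Each $\pd W/\pd z_j$ is a formal linear combination of fields of $\cL T$ evaluated at $W$.
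\end{enumerate}
\end{prop}
\begin{proof}
Let $\hat{\cL S}$ be the module of formal vector fields on $\cc^n$ that is generated, in the formal coordinates $(z,W)$, by the $\pd/\pd z_j$ and by $\cL T$. It is saturated and involutive, of rank $p+d$.

Take the convergent $\psi_i=g_i(W_r)$ of Proposition~\ref{rank}, defined near a point of $\Omega$. There $M_r$ is totally real of dimension $n$ and depends analytically on $r$. So $\psi_i$ is the restriction of a function $f_i$ holomorphic in $(r,z,w)$. The $r$-series $f_i$ and $g_i(W_r)$ agree on $M_r$. They are therefore equal, since the first nonzero coefficient of their difference would vanish on $M_0$.

It follows that $\delta_r^*\hat{\cL S}$ annihilates the $k-d$ independent functions $f_i$. By comparing ranks, it spans the kernel of their differentials in $(z,w)$. Write the span of $\hat{\cL S}$ as the graph of a matrix over $p+d$ of the coordinate directions. Up to powers of $r$, the entries of this matrix composed with $\delta_r$ are quotients of minors of the Jacobian matrix of the $f_i$. By Lemma~\ref{mero} the entries are quotients of convergent series. So $\hat{\cL S}$ is the kernel of a convergent matrix. By flatness it is the completion of a saturated involutive module $\cL S$ of holomorphic vector fields.

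Choose $X_j\in\cL S$ with $X_jz_l=\delta_{jl}$, agreeing to high order with the field $\pd/\pd z_j$ of the coordinates $(z,W)$. Define new coordinates by
$$
(z,w')\mapsto e^{z_1X_1}\circ\dots\circ e^{z_pX_p}(0,w').
$$
Then $w'$ agrees to high order with $\vartheta^{-1}(W)$, so $w'=w+O(3)$. By Lemma~\ref{flow} these flows preserve $\cL S$. Hence the new coordinate fields $\pd/\pd z_j$ belong to $\cL S$, which gives (b).

In particular $\cL S$ is invariant under translations in $z$. So it is generated by the $\pd/\pd z_j$ and a saturated involutive module $\cL Y$ of fields in $w'$ alone. Restricting to $z=0$ the fields of $\hat{\cL S}$ that annihilate $z$ gives (a).
\end{proof}

We use these coordinates from now on; $M$ still has the form \eqref{M}. Let $Y_1,\dots,Y_N$ generate $\cL Y$, and let $E$ be as in Lemma~\ref{flow}. A path is \emph{admissible} for a family of fields $Y_i$ if
$$\dot w=\sum b_i(t)Y_i(w)$$
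with piecewise continuous complex functions $b_i$. Its \emph{length} is $\int|b|\,dt$.

\subsection{A convergent reflection}

\begin{prop}\label{refl}
There is a germ of an anti-holomorphic map $c(w)=\ov w+O(|w|^2)$ with the following properties.
\begin{enumerate}
\item[(a)] $dc$ maps each $Y_i$ to a combination of the $Y_l\circ c$ with anti-holomorphic coefficients.
\item[(b)] For $(z,w)\in M$ near $0$, the points $w$ and $c(w)$ are joined by an admissible path whose length tends to $0$ with $(z,w)$.
\end{enumerate}
\end{prop}
\begin{proof}
We complexify $M$ by the variables $\xi=(z,\zeta,x)\in\cc^n$, where $\zeta$ replaces $\ov z$. Put $F=F(z,\zeta,x)$ and $F^*=\ov F(\zeta,z,x)$.

\emph{A formal reflection.} Let $\hat\kappa=\vartheta^{-1}\circ\ov\vartheta$. Since $\ov{\cL T}=\cL T$, it maps the completion of $\ov{\cL Y}$ onto that of $\cL Y$. For $0\leq t\leq1$ consider the three formal paths
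$$
\vartheta^{-1}W(tz,F),\qquad\vartheta^{-1}e^{(1-t)V}\bigl(\ov W(\zeta,F^*)\bigr),\qquad\vartheta^{-1}\ov W((1-t)\zeta,F^*).
$$
By \eqref{nf} they form a chain from $F$ to $\hat\kappa(F^*)$. By Proposition~\ref{conv}, each of them satisfies an equation $\dot w=\sum b_iY_i(w)$. Here the $b_i$ are formal series in $\xi$ that vanish at $\xi=0$ and have coefficients polynomial in $t$.

Along the chain, solve $\dot s=b\,B(s,F)^{-1}$ formally, starting from $s=0$. By Lemma~\ref{flow}, $E(s,F)$ satisfies the same equation as the path. We obtain a formal series $\hat s(\xi)$ with $\hat s(0)=0$ and
\begin{equation}\label{hats}
E(\hat s,F)=\hat\kappa(F^*).
\end{equation}

\emph{Approximation.} The map $\pi=(z-\zeta,F^*)$ of $(\cc^n,0)$ to itself is finite, because its weighted homogeneous leading part has an isolated zero. Denote the coordinates of the target by $(t,\omega)\in\cc^p\times\cc^k$. The ring $\cc\{\xi\}$ is a free module over $\pi^*\cc\{t,\omega\}$, with a basis $m_0=1,m_1,\dots,m_L$ such that $m_l(0)=0$ for $l\geq1$. This is also a basis for the formal rings.

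Write $\hat s=\sum(\hat\sigma_l\circ\pi)m_l$. By the preparation theorem with parameters $\sigma$ near $\hat\sigma(0)$,
$$
E\Bigl(\sum\sigma_lm_l(\xi),F(\xi)\Bigr)=\sum G_l(\pi(\xi),\sigma)\,m_l(\xi)
$$
with holomorphic $G_l$. By \eqref{hats}, $\hat\sigma(t,\omega)$ solves the analytic system $G_1=\dots=G_L=0$, and $G_0(t,\omega,\hat\sigma)=\hat\kappa(\omega)$.

By Artin's theorem \cite{Ar68}, a formal solution of an analytic system agrees to any prescribed order with a convergent solution. We thus obtain convergent $s(\xi)$ and $\kappa(t,\omega)$ such that $s(0)=0$, $\kappa=\omega+O(|(t,\omega)|^2)$ and
\begin{equation}\label{s}
E(s,F)=\kappa(z-\zeta,F^*).
\end{equation}

\emph{Tangency.} Let $\cL N$ be the module of holomorphic $1$-forms annihilating $\cL Y$. It has rank $k-d$. If $\alpha\in\cL N$, Lemma~\ref{flow} shows that $E^*\alpha$ contains no $ds$ and annihilates the $Y_i(w)$. So $E^*\alpha$ is a combination of elements of $\cL N$ with coefficients holomorphic in $(s,w)$.

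By \eqref{hats}, the span of $(F^*)^*\ov{\cL N}$ over the field of fractions is then contained in that of the pull-back of $\cL N$ by $F$. The two spans are equal, because $F$ and $F^*$ have generic rank $k$. By \eqref{s}, they contain $(\kappa\circ\pi)^*\cL N$. Since $\pi$ has generic rank $n$, we conclude that $\kappa^*\cL N$ lies in the span of the forms $\ov{\cL N}$ in the variables $\omega$.

Thus $\cL N$ annihilates the vectors $\pd\kappa/\pd t_j$ and $\pd_\omega\kappa\cdot\ov Y_i$. As $\kappa(t,\cdot)$ is invertible and $\cL Y$ is saturated, these vectors are combinations of the $Y_l\circ\kappa$ with holomorphic coefficients.

Put $c(w)=\kappa(0,\ov w)$. This satisfies (a). For (b), let $(z,w)\in M$. By \eqref{s}, the flow of $\sum s_iY_i$ joins $w$ to $\kappa(z-\ov z,\ov w)$. The path $\kappa((1-\lambda)(z-\ov z),\ov w)$, $0\leq\lambda\leq1$, is admissible of length $O(|z|)$ and ends at $c(w)$.
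\end{proof}

\section{An upper bound for the hull}\label{secupper}

\subsection{Uniform charts}
For a family of vector fields as in Lemma~\ref{flow}, let $\dist$ denote the infimum of the lengths of admissible paths.

\begin{lemma}\label{chart}
Suppose in addition that the $Y_i$ span $\cc^k$ at every point. There are constants $\rho,C>0$, depending only on $N$, the ball and the bounds, with the following property. For each $w_0$ near the center one can select $k$ of the fields, say $Y_1,\dots,Y_k$, so that
$$\Phi(t)=\exp\Bigl(\sum_{i\leq k}t_iY_i\Bigr)(w_0)$$
is biholomorphic on $\{|t|<2\rho\}$. Moreover, for $|t|\leq\rho$:
\begin{enumerate}
\item[(a)] $\dist(\Phi(t),\Phi(t'))\leq C|t-t'|$ if $|t'|<2\rho$;
\item[(b)] if $\dist(\Phi(t),w)<\rho/C$, then $w=\Phi(t')$ with $|t-t'|\leq C\dist(\Phi(t),w)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Select $k$ fields whose determinant at $w_0$ has the largest modulus. By Cramer's rule, $Y_l(w_0)=\sum_{i\leq k}C_{li}Y_i(w_0)$ with $|C_{li}|\leq1$. In the frame $\pd_wE\cdot Y_i(w_0)$, $i\leq k$, Lemma~\ref{flow} shows that $Y_l(\Phi)$ has components $C_{li}+O(|t|)$. It also shows that $\pd\Phi/\pd t_l$ has components $\delta_{li}+O(|t|)$.

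So $\Phi$ is a local biholomorphism on a ball of uniform radius. On this ball the fields $\tilde Y_l=\Phi^*Y_l$ are holomorphic and uniformly bounded, and $\tilde Y_i=\pd/\pd t_i+O(|t|)$ for $i\leq k$. Then (a) follows by joining $t$ to $t'$ by a segment, and (b) follows by lifting admissible paths.

It remains to prove injectivity for small $\rho$. Suppose that $\Phi(t)=\Phi(t')=w$ with $t\neq t'$. By the inverse function theorem, $t'=\exp(\sum_{i\leq k}s_i\tilde Y_i)(t)$ with $0<|s|=O(\rho)$. The field $Y=\sum s_iY_i$ then satisfies $e^Y(w)=w$ and $Y(w)\neq0$. Its Lipschitz constant $L$ is $O(\rho)$, so
$$|e^Y(w)-w-Y(w)|\leq(e^L-1)|Y(w)|<|Y(w)|.$$
This is a contradiction.
\end{proof}

\subsection{Proof of Theorem~\ref{fol}}
We use Rossi's local maximum principle \cite{Ro60} in the following form. Let $K'\subset\cc^k$ be compact and let $O$ be a bounded open set. If $\phi$ is smooth and plurisubharmonic near $\ov O$, then its maximum on $\widehat{K'}\cap\ov O$ is attained on
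$$(\widehat{K'}\cap\pd O)\cup(K'\cap\ov O).$$
Otherwise a strictly plurisubharmonic perturbation of $\phi$ would produce, through its Levi polynomial, a local peak point of $\widehat{K'}$ outside $K'$.

Let $K'$ be the projection of $K$ to the $w$-space. Then $\widehat K$ projects into $\widehat{K'}$. For $0<\eta\leq1$ consider the family
$$
Y_1,\dots,Y_N,\ \eta\,\pd/\pd w_1,\dots,\eta\,\pd/\pd w_k .
$$
It spans $\cc^k$. It satisfies the hypotheses of Lemma~\ref{flow} on a fixed ball, with bounds independent of $\eta$, because $[Y_i,\eta\pd_j]$ is a bounded combination of the $\eta\pd_l$.

Let $\dist_\eta$ be the corresponding distance and put $\varrho_\eta(w)=\dist_\eta(w,c(w))$. Clearly $\varrho_{\eta/2}\leq2\varrho_\eta$. By Proposition~\ref{refl} (a), $c$ is Lipschitz for $\dist_\eta$ near $0$, with a constant $C_1$ independent of $\eta$.

With $\rho,C$ from Lemma~\ref{chart}, fix $R$ and then $\delta$ so small that
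$$
2R\leq\rho,\qquad C\delta<R,\qquad\delta+2C_1CR<\rho/C .
$$
Let $\e'>0$ satisfy $\e'\leq\delta$ and $2C\e'\leq\delta$. If $K$ is small enough, then $\varrho_1\leq\delta$ on $\widehat{K'}$. Also, by Proposition~\ref{refl} (b), $\varrho_\eta\leq\e'$ on $K'$ for all $\eta$.

Suppose that $\varrho_\eta\leq\delta$ on $\widehat{K'}$ for some $\eta$. Take $w_0\in\widehat{K'}$, and let $\Phi$ be its chart for this $\eta$. For $|t|\leq2R$ we have
$$\dist_\eta(w_0,c(\Phi(t)))\leq\delta+2C_1CR<\rho/C.$$
So $\tilde c=\Phi^{-1}\circ c\circ\Phi$ is defined and anti-holomorphic for $|t|<2R$. The function
$$
\phi(t)=|\tilde c(t)-t|^2-|t|^2
$$
is plurisubharmonic, since it differs from $|\tilde c(t)|^2$ by a pluriharmonic function. By Lemma~\ref{chart} (b):
\begin{itemize}
\item at the points of $\widehat{K'}$ with $|t|=R$, we have $\phi\leq C^2\delta^2-R^2<0$;
\item at the points of $K'$ with $|t|\leq R$, we have $\phi\leq(C\e')^2$.
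\end{itemize}
The local maximum principle gives $|\tilde c(0)|\leq C\e'$. By the definition of $\Phi$, this means that
\begin{equation}\label{eta}
c(w_0)=\exp\Bigl(\sum s_iY_i+\eta\sum s_j'\,\pd/\pd w_j\Bigr)(w_0),\qquad|(s,s')|\leq C\e'.
\end{equation}
In particular $\varrho_\eta\leq C\e'$ on $\widehat{K'}$, and so $\varrho_{\eta/2}\leq\delta$ there.

By induction, \eqref{eta} holds for all $\eta=2^{-l}$. Letting $l\to\infty$ along a subsequence gives \eqref{leaf} with $|s|\leq C\e'$. As $\e'$ can be taken arbitrarily small, the theorem is proved. \qed

\subsection{Proof of Theorem~\ref{main} (ii)}
Let $S$ be the real analytic set $\{(w,s)\colon E(s,w)=c(w)\}$, cut down to a small closed polydisc. Its projection $S'$ to the $w$-space is subanalytic. By Theorem~\ref{fol}, $\widehat K\subset\cc^p\times S'$. It suffices to show that $\dim S'\leq k+d$, since $2p+k+d=n+p+d$ and (i) gives the reverse inequality.

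Let $(\dot w,\dot s)$ be tangent to a stratum of $S$. Let $P$ be the span of the $Y_i$ at the point $E(s,w)$, so that $\dim_{\cc}P\leq d$. By Lemma~\ref{flow}, $\dot w$ lies in the kernel of the real linear map
$$
T=\pd_wE-dc\colon\ \cc^k\to\cc^k/P .
$$
Since $dc$ is anti-linear, $Tv-iT(iv)=2\,\pd_wE\cdot v$ modulo $P$. So the range of $T$ spans $\cc^k/P$ over $\cc$, and $T$ has real rank at least $k-d$. Its kernel has dimension at most $k+d$. The projection therefore has rank at most $k+d$ on every stratum of $S$. \qed

\section{Flattening and examples}

\begin{proof}[Proof of Corollary~\ref{flat}]
By Theorem~\ref{main}, (c) means that $d=0$. In that case $\cL Y=0$, and Proposition~\ref{refl} gives $c(w)=w$ on $M$. The holomorphic map $w+\ov{c(w)}=2w+O(|w|^2)$ is then real on $M$. This proves (b), and (b) implies (a).

Assume (a), and let $f_1,\dots,f_k$ be the formal series, with $f_i(0)=0$. By Lemma~\ref{dec} and reality, their parts of weight $1$ vanish and their parts of weight $2$ are independent real linear forms in $w$. The $r$-series $r^{-2}f_i\circ\delta_r$ are holomorphic on the discs $\var_j$ and real on their boundaries. So they are $k$ independent first integrals of $\mathfrak L$, and $d=0$ by Proposition~\ref{rank}.
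\end{proof}

\begin{proof}[Proof of Corollary~\ref{generic}]
For $0\leq\nu\leq k$, consider
$$
w=q+iP,\qquad P=\bigl(\RE(z_1^2\ov z_2),\dots,\RE(z_1^{\nu+1}\ov z_2),0,\dots,0\bigr).
$$
Then \eqref{nf} holds with $W=w$ and $V=2iP\cdot\pd_w$. The $V_a$ are constant fields spanning $\pd/\pd w_1,\dots,\pd/\pd w_\nu$. Hence $d=\nu$.

For a general $M$, let $a=(l,-1,0,\dots,0)$ with $l\geq2$. In the construction of Proposition~\ref{formal}, the vector $V_a(0)$ is the coefficient of $e_a$ in $F-\ov F$, plus a polynomial in Taylor coefficients of lower weight. So these vectors can serve as independent coordinates on the spaces of jets of $F$. If $d<k$, all of them lie in a proper subspace of $\cc^k$, which is a condition of infinite codimension.
\end{proof}

\begin{exmp}\label{deck}
Let $k=p\geq2$ and $\gamma_j\neq0$. Consider
$$
w_j=\frac{(z_j+2\gamma_j\ov z_j+b_j(z,\ov z))^2}{4\gamma_j}+\Bigl(\gamma_j-\frac1{4\gamma_j}\Bigr)z_j^2,\qquad b_j=O(2).
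$$
This has the form \eqref{M}. On the complexification, $z$ and the $p$ expressions that are squared form a system of coordinates. Changing the signs of these expressions gives $2^p$ deck transformations, so condition D of \cite{GS19} holds.

Take $b_j=z_{j+1}^2$, with indices modulo $p$. The mixed cubic part of $F_j$ is then $\ov z_jz_{j+1}^2$, and the corresponding field $V_a$ equals $\pd/\pd w_j$ at the origin. Thus $d=p$. The requirement that the $V_a(0)$ with $|a|=3$ span $\cc^p$ is the nonvanishing of a real polynomial in the quadratic part of $b$. So for an open dense set of such quadratic parts the hull has dimension $4p$, in contrast with the dimension $3p$ of the abelian case.
\end{exmp}

\begin{exmp}\label{darboux}
Let $k=p=2$ and $h=z_1\ov z_2+\ov z_1z_2$. Let $\alpha_1,\alpha_2$ be nonzero real numbers with irrational ratio, and consider
$$
w_j=q_je^{i\alpha_jh},\qquad j=1,2.
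$$
Then \eqref{nf} holds with $W=w$ and $V=2ihY$, where $Y=\alpha_1w_1\pd_{w_1}+\alpha_2w_2\pd_{w_2}$. So $d=1$, and the hull has dimension $7$ in $\cc^4$.

Let $f$ be holomorphic and real on $M$. Then $f\circ\delta_r$ is constant on the discs $\var_j$. By Lemma~\ref{first}, $f$ depends only on $w$ and $Yf=0$, so $f$ is constant. Thus the hull has no interior, although no nonconstant holomorphic function is real on $M$.
\end{exmp}

\begin{thebibliography}{NSW85}
\bibitem[Al81]{Al81} H. Alexander, \emph{Hulls of deformations in $\cc^n$}, Trans. Amer. Math. Soc. 266 (1981), 243--257.
\bibitem[Ar68]{Ar68} M. Artin, \emph{On the solutions of analytic equations}, Invent. Math. 5 (1968), 277--291.
\bibitem[BR90]{BR90} M. S. Baouendi and L. P. Rothschild, \emph{Cauchy--Riemann functions on manifolds of higher codimension in complex space}, Invent. Math. 101 (1990), 45--56.
\bibitem[Be81]{Be81} E. Bedford, \emph{Stability of the polynomial hull of $\mathbf T^2$}, Ann. Scuola Norm. Sup. Pisa 8 (1981), 311--315.
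\bibitem[Bi65]{Bi65} E. Bishop, \emph{Differentiable manifolds in complex Euclidean space}, Duke Math. J. 32 (1965), 1--21.
\bibitem[DTZ05]{DTZ05} P. Dolbeault, G. Tomassini and D. Zaitsev, \emph{On boundaries of Levi-flat hypersurfaces in $\cc^n$}, C. R. Math. Acad. Sci. Paris 341 (2005), 343--348.
\bibitem[Ga73]{Ga73} A. M. Gabrielov, \emph{Formal relations between analytic functions}, Math. USSR Izv. 7 (1973), 1056--1088.
\bibitem[Gl94]{Gl94} J. Globevnik, \emph{Perturbation by analytic discs along maximal real submanifolds of $\cc^N$}, Math. Z. 217 (1994), 287--316.
\bibitem[GS16]{GS16} X. Gong and L. Stolovitch, \emph{Real submanifolds of maximum complex tangent space at a CR singular point, I}, Invent. Math. 206 (2016), 293--377.
\bibitem[GS19]{GS19} X. Gong and L. Stolovitch, \emph{Real submanifolds of maximum complex tangent space at a CR singular point, II}, J. Differential Geom. 112 (2019), 121--198.
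\bibitem[GS26]{GS26} X. Gong and L. Stolovitch, \emph{A survey on normal forms of real submanifolds with CR singularity}, arXiv:2605.13157.
\bibitem[Hu98]{Hu98} X. Huang, \emph{On an $n$-manifold in $\cc^n$ near an elliptic complex tangent}, J. Amer. Math. Soc. 11 (1998), 669--692.
\bibitem[HK95]{HK95} X. Huang and S. G. Krantz, \emph{On a problem of Moser}, Duke Math. J. 78 (1995), 213--228.
\bibitem[HY17]{HY17} X. Huang and W. Yin, \emph{Flattening of CR singular points and analyticity of the local hull of holomorphy II}, Adv. Math. 308 (2017), 1009--1073.
\bibitem[KW82]{KW82} C. E. Kenig and S. M. Webster, \emph{The local hull of holomorphy of a surface in the space of two complex variables}, Invent. Math. 67 (1982), 1--21.
\bibitem[KW84]{KW84} C. E. Kenig and S. M. Webster, \emph{On the hull of holomorphy of an $n$-manifold in $\cc^n$}, Ann. Scuola Norm. Sup. Pisa 11 (1984), 261--280.
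\bibitem[Mo85]{Mo85} J. Moser, \emph{Analytic surfaces in $\cc^2$ and their local hull of holomorphy}, Ann. Acad. Sci. Fenn. Ser. A I Math. 10 (1985), 397--410.
\bibitem[MW83]{MW83} J. Moser and S. M. Webster, \emph{Normal forms for real surfaces in $\cc^2$ near complex tangents and hyperbolic surface transformations}, Acta Math. 150 (1983), 255--296.
\bibitem[NSW85]{NSW85} A. Nagel, E. M. Stein and S. Wainger, \emph{Balls and metrics defined by vector fields I: Basic properties}, Acta Math. 155 (1985), 103--147.
\bibitem[Ro60]{Ro60} H. Rossi, \emph{The local maximum modulus principle}, Ann. of Math. 72 (1960), 1--11.
\bibitem[St11]{St11} B. Street, \emph{Multi-parameter Carnot--Carath\'eodory balls and the theorem of Frobenius}, Rev. Mat. Iberoam. 27 (2011), 645--732.
\bibitem[Tu88]{Tu88} A. E. Tumanov, \emph{Extension of CR-functions into a wedge from a manifold of finite type}, Mat. Sb. 136 (1988), 128--139.
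\bibitem[Tu94]{Tu94} A. E. Tumanov, \emph{Connections and propagation of analyticity for CR functions}, Duke Math. J. 73 (1994), 1--24.
\end{thebibliography}

\end{document}
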